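\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Ci}{\mathbb S}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathfrak X}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The tropical generalized Hodge conjecture]{The tropical generalized Hodge conjecture and its failure for K\"ahler varieties}
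\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We formulate a tropical analogue of Grothendieck's generalized Hodge conjecture. We prove it, with integer coefficients and in all bidegrees, for smooth projective tropical varieties, for tropical tori, and for compact smooth tropical varieties defined over $\Q$, projective or not. We then determine exactly the bidegrees and coniveaus in which it holds for all compact smooth tropical varieties. In every other case it fails for a K\"ahler variety. In particular, the tropical Hodge conjecture does not extend to K\"ahler threefolds.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the main theorems}

\subsection{Tropical generalized Hodge conjecture}
Our main result describes the coniveau filtration on tropical cohomology.

\begin{thm}[Generalized Hodge conjecture]\label{thm:GHC}
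Let $X$ be a compact smooth tropical variety of dimension $n$ which is
\[
\text{\rm(a) projective,}\qquad\text{\rm(b) a tropical torus,}\qquad\text{or}\qquad\text{\rm(c) defined over $\Q$.}
\]
Let $0\le c\le \min(p,q)$. A class $\alpha\in H^{p,q}(X,\Z)$ is supported on a tropical cycle of codimension $c$ if and only if it has Hodge coniveau at least $c$. In case {\rm(a)}, the cycle can be chosen effective.
\end{thm}

The three classes of varieties are defined in Section~\ref{sec:prelim}. No rationality is assumed in (a) and (b), and no projectivity in (b) and (c). Let $N\colon H^{p,q}(X,\R)\to H^{p-1,q+1}(X,\R)$ be the tropical monodromy operator. The two conditions in the theorem mean the following.
\begin{itemize}
\item The class $\alpha$ is \emph{supported on} a closed polyhedral subspace $Z$ if its Poincar\'e dual comes from $H_{n-p,n-q}(Z,\Z)$. This is the tropical homology of $Z$ itself, so the coefficients must be tangent to $Z$. A cycle is identified here with its support.
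\item The class $\alpha$ has \emph{Hodge coniveau at least $c$} if its rational image lies in a subspace $V\subseteq\bigoplus_{p',q'\ge c}H^{p',q'}(X,\Q)$ such that $V\otimes\R$ is stable under $N$.
\end{itemize}
The formulation is modelled on Grothendieck's \cite{Gro69}, with $N$-stable rational subspaces in the role of sub-Hodge structures.

For $p=q=c$, the theorem says that the integral classes killed by $N$ are the classes of tropical cycles. Amini and Piquerez proved this with rational coefficients when $X$ is both projective and rationally triangulable \cite[Theorem 1.1]{AP20b}, and conjectured it for all projective $X$. For abelian varieties it is a question of Kontsevich \cite{Zha20}. Mikhalkin and Zharkov had shown that $N$ kills cycle classes \cite{MZ14}. Jell, Rau and Shaw had settled the case $p=q=c=1$ over $\Z$, with neither projectivity nor rationality \cite{JRS18}. We know of no earlier treatment of the tropical coniveau filtration beyond the case $p=q=c$. Tropical cycles need not lift to algebraic ones, and we claim nothing about complex varieties, for which the integral statement is false \cite{AH62,EGS25}.

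The theorem of Jell, Rau and Shaw suggests that the hypotheses (a)--(c) might be superfluous. We determine exactly when they are.

\begin{thm}\label{thm:range}
Let $0\le c\le\min(p,q)$ and $p,q\le n$.
\begin{enumerate}
\item If $c\le1$ or $p+q-c\ge n$, the equivalence of Theorem~\ref{thm:GHC} holds for every compact smooth tropical variety of dimension $n$.
\item In all other cases it fails, even with rational coefficients, for some compact smooth K\"ahler tropical variety of dimension $n$.
\end{enumerate}
\end{thm}

Thus coniveau one is unconditional in every bidegree. The ordinary Hodge conjecture holds for all compact smooth tropical varieties of dimension $n$ precisely in codimensions $0$, $1$ and $n$, and it first fails for curves on a threefold. The classical K\"ahler counterexamples of Zucker and Voisin \cite{Zuc77,Voi02} are tori, which cannot serve here by Theorem~\ref{thm:GHC}. Ours is a flat torus bundle over the complete graph on four vertices.

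\subsection{Lifting classes to exterior powers of affine functions}
Both positive results pass through a criterion valid for every $X$. Let $F^p$ be the sheaf of integral $p$-forms. In Section~\ref{sec:lift} we consider a quotient $K^p$ of the $p$-th exterior power, over $\Z$, of the sheaf of integral affine functions. It fits in a truncated Koszul complex
\[
\K^p_d=\bigl[\Sym^d_\Z\R\otimes K^{p-d}\longrightarrow\cdots\longrightarrow\R\otimes K^{p-1}\longrightarrow K^p\bigr],
\]
placed in degrees $-d,\dots,0$, which maps to $F^p$.

\begin{thm}\label{thm:criterion}
Let $X$ be a compact smooth tropical variety and let $0\le c\le\min(p,q)$. Every class in the image of
\[
\HH^q(X,\K^p_{p-c})\longrightarrow H^{p,q}(X,\Z)
\]
is supported on a tropical cycle of codimension $c$. The cycle can be chosen effective if $X$ is projective.
\end{thm}

The obstruction to lifting lies in a $\Q$-vector space. This is why integer coefficients cause no trouble. For instance, every torsion class of bidegree $(p,q)$ on any such $X$ is supported in codimension $\min(p,q)$.

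The sheaves $K^p$ are analogues of Milnor $K$-sheaves; related tropical $K$-groups appear in \cite{Mik20}. One may also view $K^p$ as the sheaf of forms on the total space of a degeneration with many parameters, in the spirit of the Gauss--Manin description of $N$ in \cite{Mik26}. In the projective case we lift classes by Deligne's degeneration argument \cite{Del68}, using the hard Lefschetz theorem of \cite{AP20a}.

\subsection{Construction of the support}
We represent a lifted class by a polyhedral chain. We filter such chains by their \emph{level}, which measures the dimension needed to contain a cell together with its coefficient. The filtration is akin to the weight filtrations of \cite{IKMZ19,AP20a}. Each graded piece of level greater than $n-c$ turns out to resolve a soft sheaf. The level of the chain can therefore be lowered to $n-c$, and it then lies on a cycle of that dimension.

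\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes the conventions and the results we quote. Section~\ref{sec:lift} treats the lifting problem, and Section~\ref{sec:level} the level filtration. Theorems~\ref{thm:criterion}, \ref{thm:GHC} and \ref{thm:range}(1) are proved in Section~\ref{sec:support}. The counterexamples occupy Section~\ref{sec:example}.

\section{Preliminaries on tropical varieties}\label{sec:prelim}

We use the notions of \cite[Section 2]{AP20b} and \cite{JRS18}, in the sheaf-theoretic form of \cite{GS23}. Tensor products are over $\Z$.

\subsection{Smooth tropical varieties}
Polyhedra are defined by inequalities with integral linear parts and arbitrary real constant terms. For a polyhedron $\sigma$, we write $T_\sigma$ for its tangent lattice, $M_\sigma$ for the dual lattice, and $\A(\sigma)$ for its group of integral affine functions.

Put $\T=\R\cup\{\infty\}$. A smooth tropical variety $X$ of dimension $n$ has charts in sets $|\Sigma|\times\T^r$, with $\Sigma$ a rational Bergman fan of dimension $n-r$, and extended integral affine transition maps. Each point $x$ has a chart in which $x=(0,\infty,\dots,\infty)$. We call any fan structure on the corresponding set $|\Sigma|$ a \emph{local fan} at $x$. Unimodular local fans are cofinal under subdivision. The points with a given $r$ form a stratum $X_r$, which is smooth of dimension $n-r$ and has no points at infinity.

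The three classes of Theorem~\ref{thm:GHC} are as follows.
\begin{itemize}
\item[(a)] $X$ is \emph{projective} if it is the canonical compactification of a polyhedral complex $Y\subseteq\R^\nu$ with smooth support whose recession fan $Y_\infty$ is unimodular and quasi-projective. The vertices of $Y$ are arbitrary.
\item[(b)] A \emph{tropical torus} is the quotient of $\R^n$ by any lattice of translations.
\item[(c)] $X$ is \emph{defined over $\Q$} if it has an atlas as above whose transition maps have rational constant terms.
\end{itemize}
The varieties of \cite[Theorem 1.1]{AP20b} satisfy both (a) and (c). A variety without points at infinity is called \emph{K\"ahler} if it has local potentials which are restrictions of smooth strictly convex functions in charts, and whose differences are locally affine with real slopes.

Tropical cycles have integer weights of any sign. They are \emph{effective} if the weights are nonnegative.

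\subsection{Homology and Poincar\'e duality}\label{sec:PD}
On a polyhedral space, $F_k(x)$ is the sum of the groups $\ext^kT_\eta$ over the polyhedra $\eta$ through $x$ in its stratum. The sheaf $F^k$ is the dual system. We have $H_{k,j}(X,\Z)=H_j(X,F_k)$ and $H^{p,q}(X,\Z)=H^q(X,F^p)$. For smooth $X$, the algebra $F^\bullet_x$ is generated by $F^1_x$ \cite{Zha13}.

We use integral Poincar\'e duality \cite[Theorem 5.3]{JRS18}, \cite{GS23} in two forms.

\emph{Local form.} Let $\Sigma$ be a Bergman fan of dimension $n$. The Borel--Moore complex $\bigoplus_{\sigma\in\Sigma}F_k(\sigma)$ has homology only in degree $n$. Contraction with the fundamental chain identifies this homology with $F^{n-k}_0$. The same applies to the star fans $\Sigma^\tau$, which are Bergman.

\emph{Global form.} For $X$ compact and smooth, cap product with $[X]$ is an isomorphism $H^{p,q}(X,\Z)\to H_{n-p,n-q}(X,\Z)$. Homology is computed by the sheaves of geometric chains modulo subdivision. Up to sign, the duality is induced by the morphism of sheaves that sends a section $g$ of $F^p$ to the contraction of the fundamental chain by $g$.

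\subsection{Monodromy}
On any compact polyhedral space, the eigenwave \cite{MZ14,JRS18} sends a simplex $[x_0,\dots,x_j]$ with coefficient $w$ to $[x_0,\dots,x_{j-1}]$ with coefficient $w\wedge(x_j-x_{j-1})$. It commutes with push-forward. Its transpose is the operator $N$, see \cite[Section 5]{AP20b}. Up to signs, $N$ is a derivation, and Poincar\'e duality takes it to the eigenwave.

From now on $X$ is compact and smooth. Write
\[
N=\sum_a t_aN_a,
\]
where the $N_a$ are rational operators and the real numbers $t_a$ are linearly independent over $\Q$.

\begin{lemma}\label{lem:easy}
Let $p,q\ge c$. A class $\alpha\in H^{p,q}(X,\Z)$ has Hodge coniveau at least $c$ if and only if its rational image is killed by every product of $p-c+1$ of the operators $N_a$. This is the case if $\alpha$ is supported on a closed polyhedral subspace $Z$ of dimension at most $n-c$.
\end{lemma}

\begin{proof}
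For a rational subspace $V$, the space $V\otimes\R$ is $N$-stable if and only if $V$ is stable under each $N_a$. The smallest such $V$ containing $\alpha$ is spanned by the images of $\alpha$ under products of the $N_a$. This gives the first assertion.

Compose the eigenwave of $Z$ with a $\Q$-linear form on $\R$ which sends $t_a$ to $1$ and the other $t_b$ to $0$. We get an operator on the rational homology of $Z$ which induces $\pm N_a$. A product of $p-c+1$ such operators maps $H_{n-p,\bullet}(Z,\Q)$ to $H_{n-c+1,\bullet}(Z,\Q)$. This group is zero, since $Z$ has no multivectors of degree $n-c+1$.
\end{proof}

\begin{remark}
As in \cite{Gro69}, the naive condition $N^{p-c+1}\alpha=0$ would not do. Take the product of three circles of lengths $\ell_1=1$, $\ell_2=t$ and $\ell_3=t/(1+t)$, with $t>0$ transcendental. The relation $\ell_1\ell_3+\ell_2\ell_3=\ell_1\ell_2$ yields a class of bidegree $(2,1)$ killed by $N^2$. The $\ell_a$ are independent over $\Q$, and this class is not killed by $N_1N_2$.
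\end{remark}

\subsection{Hard Lefschetz}
Let $\A$ be the sheaf of real-valued integral affine functions on $X$. It is an extension of $F^1$ by the constant sheaf $\R$. Put $H^w=\bigoplus_{p+q=w}H^{p,q}(X,\Q)$.

\begin{prop}\label{prop:HL}
If $X$ is projective, there is a class $\widetilde\omega\in H^1(X,\A)$ whose image $\omega\in H^{1,1}(X,\Q)$ induces isomorphisms $\omega^b\colon H^{n-b}\to H^{n+b}$ for all $b\ge0$.
\end{prop}

\begin{proof}
Let $h$ be a strictly convex conewise integral linear function on $Y_\infty$. For $\sigma\in Y_\infty$, choose an integral linear form $m_\sigma$ equal to $h$ on $\sigma$. Let $U_\sigma$ be the part of $X$ in the affine tropical toric variety of $\sigma$. The differences $m_\sigma-m_\tau$ are sections of $\A$ on $U_\sigma\cap U_\tau$ and define $\widetilde\omega$. Up to sign, $\omega$ is the restriction of the toric class of $h$.

Suppose that $Y$ has rational vertices. After rescaling the lattice, its support has a unimodular structure with the same recession fan \cite[Proposition 1.3]{Mik26}. The assertion is then the hard Lefschetz part of the main theorem of \cite{AP20a}.

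In general, let $f_i(x)=c_i$, with $f_i$ integral linear, be the hyperplanes used to define the faces of $Y$. By Fourier--Motzkin elimination, the set of sign vectors of this arrangement is determined by the signs of finitely many rational linear forms in $(c_i)$. Some rational vector $(c'_i)$ gives these forms the same signs. Replacing $c_i$ by $c'_i$, we obtain a complex $Y'$ with rational vertices. It has the same face poset, tangent lattices, recession cones and star fans as $Y$.

The two compactifications therefore have the same face poset, the same coefficient systems $F^p$, and the same cocycle defining $\omega$. Their cohomology rings are isomorphic, compatibly with $\omega$.
\end{proof}

\section{Exterior powers of affine functions and the lifting problem}\label{sec:lift}

\subsection{The complex $\K^p_d$}
Put $\Lambda^i=\ext^i_\Z\R$ and $P^s=\Sym^s_\Z\R$. These groups are $\Z$ in degree zero. In positive degree they are the exterior and symmetric powers of the $\Q$-vector space $\R$. They are torsion-free, so tensoring with them is exact and commutes with the cohomology of $X$.

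Let $K^p$ be the quotient of $\ext^p_\Z\A$ by the sections whose restriction to $\ext^p\A(\eta)$ vanishes for every $n$-dimensional polyhedron $\eta$ in their domain. Then $K=\bigoplus K^p$ is a sheaf of graded algebras over $\Lambda=\bigoplus\Lambda^i$. Evaluation at a point $x$ splits $\A_x$ and all the $\A(\eta)$ with $x\in\eta$, compatibly. Hence
\begin{equation}\label{eq:split}
K_x\simeq\Lambda\otimes F^\bullet_x .
\end{equation}
Let $J\subseteq K$ be the ideal generated by the constants. Then $J^i/J^{i+1}=\Lambda^i\otimes F^\bullet$ canonically.

Modulo $J^2$, the splittings at two points $x,y$ of a face differ by contraction with $y-x$. So, up to sign, $N$ is the connecting homomorphism of
\[
0\to\R\otimes F^{p-1}\to (K/J^2)^p\to F^p\to0 .
\]
For $p=1$ this is \cite[Proposition 3.5]{JRS18}.

The complex $\K^p_d$ has the term $P^s\otimes K^{p-s}$ in degree $-s$, for $0\le s\le d$. Its differential is
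\[
\delta(\theta_1\cdots\theta_s\otimes g)=\sum_{i=1}^s\theta_1\cdots\widehat{\theta_i}\cdots\theta_s\otimes(\theta_i\wedge g),\qquad \theta_i\in\R .
\]
The projection $K^p\to F^p$ defines a morphism $\K^p_d\to F^p$.

\subsection{Existence of lifts}

\begin{prop}\label{prop:lift}
Let $p,q\ge c$, put $d=p-c$, and let $\alpha\in H^{p,q}(X,\Z)$ have Hodge coniveau at least $c$. Suppose that $X$ is as in Theorem~\ref{thm:GHC}, or that $c\le1$, or that $p+q-c\ge n$. Then $\alpha$ lifts to $\HH^q(X,\K^p_d)$.
\end{prop}

\begin{proof}
The kernel of $\K^p_d\to F^p$ is a complex of sheaves of $\Q$-vector spaces. The obstruction to lifting $\alpha$ thus equals the obstruction to lifting its rational image, and we may tensor with $\Q$.

Filter the complexes $\K^{p'}_d\otimes\Q$ by the powers of $J$. The filtrations are finite, and we get spectral sequences
\[
E_1^i(p',q')=\bigoplus_{s=0}^dP^s\otimes\Lambda^i\otimes H^{p'-s-i,\,q'+s}(X,\Q)\ \Longrightarrow\ \HH^{q'}(X,\K^{p'}_d\otimes\Q),
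\]
with differentials $D_r\colon E^i_r(p',q')\to E_r^{i+r}(p',q'+1)$. Call $w=p'+q'-i$ the \emph{weight} of $E^i_r(p',q')$. It is the total degree of the cohomology groups that occur in it. The differential $D_r$ lowers the weight by $r-1$.

Up to signs depending on the degrees, $D_1$ is the sum of $\delta$ and of $\sum_a(t_a\wedge\cdot)\otimes N_a$. For $d=0$, the identity $D_1^2=0$ says that the $N_a$ commute. Treat the $t_a$ as indeterminates in the symmetric algebra, and put
\[
\alpha_s=\frac1{s!}\Bigl(\sum_at_aN_a\Bigr)^{s}\alpha\ \in P^s\otimes H^{p-s,q+s}(X,\Q).
\]
Then $\delta\alpha_{s+1}=\sum_at_a\otimes N_a\alpha_s$, with $t_a\in\Lambda^1$. Moreover $N_a\alpha_d=0$ for all $a$, by Lemma~\ref{lem:easy}. With suitable signs, $(\pm\alpha_s)_{0\le s\le d}$ is therefore a $D_1$-cycle in $E^0_1(p,q)$. It suffices to show that it survives to $E_\infty$.

\smallskip
\emph{Projective varieties.} Cup product with the class $\widetilde\omega$ of Proposition~\ref{prop:HL} acts on the spectral sequences and commutes with the $D_r$ up to sign. On $E_1$ it acts through $\omega$. Summing over all $(p',q')$, we see that $\omega^b$ maps the weight $n-b$ part of $E^i_1$ isomorphically to the weight $n+b$ part. Since $D_1$ preserves the weight, the same holds for $E_2^i$.

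Now argue as in \cite{Del68}. Let $r\ge2$, and suppose that $E_r=E_2$. This space is generated under $\omega$ by elements $v$ of weight $n-b$, $b\ge0$, with $\omega^{b+1}v=0$. The element $D_rv$ has weight at most $n-b-1$, where $\omega^{b+1}$ is injective. So $D_rv=0$. By induction, $D_r=0$ for all $r\ge2$.

\smallskip
\emph{Tori.} Pull-back under multiplication by $2$ acts on the spectral sequences, fixing the constants. It acts by $2^w$ in weight $w$. Hence $D_r=0$ for $r\ge2$.

\smallskip
\emph{Varieties defined over $\Q$.} Repeat the construction with the subsheaf of $\A$ of functions with rational constant terms, and with $\Q$ in place of $\R$. As $\ext^2\Q=0$, the spectral sequence has only the columns $i=0,1$. So $\alpha$ lifts to this complex, which maps to $\K^p_d$ over $F^p$.

\smallskip
\emph{The cases $c\le1$ and $p+q-c\ge n$.} We show that $E_2^i(p,q+1)=0$ for $i\ge2$. The summand $s=d$ of $E^i_1(p,q+1)$ involves $H^{c-i,\,p+q-c+1}(X,\Q)$, which vanishes in both cases. Let $(\beta_s)$ be a nonzero $D_1$-cycle, and let $s<d$ be the least index with $\beta_s\ne0$. Then $\delta\beta_s=0$. The Koszul complex $P^\bullet\otimes\Lambda^\bullet$ is exact in positive total degree, so $\beta_s=\delta\beta'$ with $\beta'$ in the summand of index $s+1\le d$. Subtracting $\pm D_1\beta'$ raises the least index. After finitely many steps we reach zero.
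\end{proof}

\section{Polyhedral chains and the level filtration}\label{sec:level}

\subsection{Coefficients}
We first work on a stratum, so that there are no points at infinity. For $k\in\Z$, let $G_k(x)$ be the group of left $\Lambda$-linear maps $K_x\to\Lambda$ that lower the degree by $k$. By \eqref{eq:split},
\[
G_k(x)\simeq\bigoplus_{i\ge0}\Lambda^i\otimes F_{k+i}(x).
\]
Transposing the restriction maps of $K$ makes $G_k$ a coefficient system for homology. It has a canonical projection $G_k\to F_k$. The algebra $K$ acts on $G=\bigoplus G_k$ by $(g\cdot a)(h)=a(h\wedge g)$.

Let $\zeta$ be an oriented polyhedron of dimension $m$, with integral affine coordinates $x_1,\dots,x_m$. Restrict an element of $K$ to $\ext\A(\zeta)$ and take its coefficient, in $\Lambda$, of $x_1\wedge\dots\wedge x_m$. This does not depend on the choice of positively oriented coordinates. It defines an element $\vol_\zeta\in G_m(x)$ for every $x\in\zeta$. In the splitting at $x$, it is the unit multivector of $\zeta$.

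A \emph{cell} is a polyhedron $\sigma$ along whose relative interior $K$ is constant. We write $G_k(\sigma)$ for the corresponding group. For a cell of dimension $j$, put
\[
S_m(\sigma)=\vol_\sigma\wedge F_{m-j}(\sigma)\subseteq G_m(\sigma).
\]
If $\sigma$ is a cone of a unimodular local fan, this group is generated by the $\vol_\zeta$ for the $m$-dimensional cones $\zeta\supseteq\sigma$. Consequently it does not depend on the point of $\sigma$ used for the splitting. It also maps into $S_m(\tau)$ when $\tau$ is a face of $\sigma$.

The \emph{level filtration} is
\[
L_mG_k(\sigma)=\sum_{m'\le m}K^{m'-k}\cdot S_{m'}(\sigma).
\]
It is stable under $K$ and under passage to faces.

\begin{lemma}\label{lem:gr}
We have $L_{k-1}G_k=0$ and $L_nG_k=G_k$. The action of $K$ induces an isomorphism
\[
\ext^{m-k}\A(\sigma)\otimes S_m(\sigma)\ \simeq\ \gr_mG_k(\sigma).
\]
For a face $\tau$ of $\sigma$, the map to $\gr_mG_k(\tau)$ is the tensor product of the restriction of functions and of the map $S_m(\sigma)\to S_m(\tau)$.
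\end{lemma}

\begin{proof}
Near an interior point of $\sigma$, the variety is the product of $\sigma$ and of a transversal fan $\Sigma^\sigma$. There $K=\ext\A(\sigma)\otimes F^\bullet(\Sigma^\sigma)$ and $S_{j+b}(\sigma)=\vol_\sigma\otimes F_b(\Sigma^\sigma)$. The $\Lambda$-dual of $\ext\A(\sigma)=\Lambda\otimes\ext M_\sigma$ is free of rank one over $\ext\A(\sigma)$, generated by $\vol_\sigma$. Therefore
\[
G(\sigma)=\bigoplus_m\ext\A(\sigma)\otimes S_m(\sigma).
\]
The affine functions vanishing on $\sigma$ map $S_m(\sigma)$ to $S_{m-1}(\sigma)$. So $L_m$ is the sum of the terms of index at most $m$, and the isomorphism does not depend on the product structure. The last assertion holds because the maps to faces are $K$-linear.
\end{proof}

\subsection{Chains}
On a stratum, let $\C_j(k)$ be the sheaf of germs of sums $\sum a_\sigma[\sigma]$. Here the $\sigma$ are oriented $j$-dimensional cells, $a_\sigma\in G_k(\sigma)$, and sums are taken modulo subdivision and the usual rule for reversing orientations. With the boundary map, this is a complex of sheaves filtered by the level.

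We extend it to $X$. Near a point of $X_r$, write $X=U\times\T^r$ with $U$ open in $X_r$, and let $y_1,\dots,y_r$ be the last coordinates. The \emph{cylinder} over a chain $a[\sigma]$ of $U$ is carried by $\sigma\times\R^r$. Its coefficient is the map that extracts the coefficient of $y_1\wedge\dots\wedge y_r$ and applies $a$ to it. A change of chart permutes the $y_i$ and adds affine functions on $U$ to them, so the cylinder is well defined. Taking cylinders commutes with the boundary and with the action of $K$, up to sign. It shifts $j$, $k$ and the level by $r$.

Let $\C_\bullet(k)$ now denote the complex of sheaves on $X$ of chains on $X_0$ which are cylinders near every point at infinity. Its restriction to $X_r$ is the complex $\C_{\bullet-r}(k-r)$ of that stratum, with the level shifted by $r$. The fundamental chain $[X]=\sum_\eta\vol_\eta[\eta]$ is a section of $\C_n(n)$.

The projection $G_k\to F_k$, followed by taking closures, maps $\C_\bullet(k)$ to the complex of geometric chains with coefficients in $F_k$. No boundary appears at infinity, because the coefficient of a cylinder is divisible by each direction $\partial/\partial y_i$.

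\subsection{Local exactness}

\begin{lemma}\label{lem:exact}
\begin{enumerate}
\item The map $g\mapsto g\cdot[X]$ makes $\C_\bullet(k)$ a resolution of $K^{n-k}$.
\item The complex $\gr_m\C_\bullet(k)$ vanishes in degrees greater than $m$ and is exact in degrees less than $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work at a point $x$ of a stratum. The stalk of $\C_\bullet(k)$ is the direct limit, over unimodular local fans $\Sigma$, of the complexes
\[
\bigoplus_i\Lambda^i\otimes\bigoplus_{\sigma\in\Sigma}F_{k+i}(\sigma).
\]
So (1) is local Poincar\'e duality.

For $\tau\in\Sigma$, let $S^m(\Sigma,\tau)$ be the complex $\bigoplus_{\sigma\supseteq\tau}S_m(\sigma)$, with $\sigma$ in degree $\dim\sigma$. It is zero in degrees greater than $m$. It is isomorphic to $S^{m-\dim\tau}(\Sigma^\tau,0)$, shifted by $\dim\tau$.

The group $M_\sigma$ has a basis indexed by the rays of $\sigma$, dual to their generators. Thus $\ext^bM_\sigma$ has a basis indexed by the $b$-dimensional faces of $\sigma$. By Lemma~\ref{lem:gr}, the level $m$ graded piece of the complex attached to $\Sigma$ is
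\begin{equation}\label{eq:stalk}
\bigoplus_{i\ge0}\ \bigoplus_{\dim\tau=m-k-i}\Lambda^i\otimes S^m(\Sigma,\tau).
\end{equation}
It remains to show that $S^m(\Sigma,0)$ is exact in degrees less than $m$, for every unimodular Bergman fan $\Sigma$. This is a form of the vanishing in \cite[Theorem 1.1]{AP20a}. We deduce it from duality by induction on $\dim\Sigma$.

We may assume $m\le\dim\Sigma$. The complex $B=\bigoplus_\sigma F_m(\sigma)$ is the summand $i=0$ for $k=m$, and it inherits the level filtration. We have $L_mB=S^m(\Sigma,0)$. For $b\ge1$, the piece $\gr_{m+b}B$ is the sum of the $S^{m+b}(\Sigma,\tau)$ with $\dim\tau=b$. By induction its homology is concentrated in degree $m+b$. So $B/L_mB$ has no homology in degrees at most $m$. For $j<m$ we get $H_j(L_mB)=H_j(B)$, which is zero by duality.
\end{proof}

\subsection{Softness}
Let $\mathcal Z_m(k)$ be the kernel of $\gr_m\C_m(k)\to\gr_m\C_{m-1}(k)$. On a stratum, its sections are the sums
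\[
\xi=\sum_\sigma g_\sigma\otimes\vol_\sigma[\sigma],\qquad \dim\sigma=m,\quad g_\sigma\in\ext^{m-k}\A(\sigma),
\]
which satisfy, at each cell $\tau$ of dimension $m-1$, the balancing condition
\begin{equation}\label{eq:bal}
\sum_{\sigma\supset\tau}\pm\,g_\sigma|_\tau\otimes\vol_\sigma=0\quad\text{in }\ext^{m-k}\A(\tau)\otimes S_m(\tau).
\end{equation}
For $m=k$ these are tropical cycles, which cannot be cut off. The key point is that for $m>k$ they can.

\begin{prop}\label{prop:soft}
The sheaves $\C_j(k)$, $L_m\C_j(k)$ and $\gr_m\C_j(k)$ are soft. If $m>k$, then $\mathcal Z_m(k)$ is soft.
\end{prop}

\begin{proof}
On the compact space $X$, soft means c-soft. This property is local, and it is stable under extensions and under extension by zero from locally closed subsets; see \cite[II.3]{God58} and \cite[Section 2.5]{KS90}. We can thus check it in a chart $|\Sigma|\subseteq\R^\nu$ of a stratum. The difference $m-k$ is the same on all strata.

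Consider a section defined near a compact set $Q$. Choose a finite union of boxes $B\subset\R^\nu$ whose interior contains $Q$, with $B\cap|\Sigma|$ inside the domain of the section. Cutting the cells along $B$ gives a finite chain which agrees with the section in the interior of $B$. This proves the first assertion.

For the second, we have in this way a finite chain $\xi$ which satisfies \eqref{eq:bal} at the cells meeting the interior of $B$. We will write it as a sum of balanced pieces with small supports.

Let $W\subset\R$ be a nonzero finitely generated subgroup containing the constant terms of the inequalities defining the cells $\sigma$, and of the affine functions used to write the $g_\sigma$. Let $\theta=(\theta_1,\dots,\theta_l)$ be a basis of $W$. Identify $\R^\nu$ with the slice $H=\R^\nu\times\{\theta\}$ of $\R^{\nu+l}$. The integral affine functions with constant term in $W$ are then the restrictions of the integral linear forms on $\R^{\nu+l}$.

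Suppose that a rational cone $\kappa$ meets $H$. Its projection to $\R^l$ is a rational cone containing $\theta$, and $\theta$ lies on no rational hyperplane. So $\theta$ is interior to this projection in $\R^l$. Hence $H$ meets the relative interior of $\kappa$, and
\[
\dim(\kappa\cap H)=\dim\kappa-l .
\]
Let $f$ be an integral linear form vanishing on $\kappa\cap H$. Applying the formula to $\kappa$ and to $\kappa\cap\{f=0\}$, we see that $f$ vanishes on $\kappa$.

Choose a complete unimodular fan $\Theta$ in $\R^{\nu+l}$ such that each cell of $\xi$ is a union of slices $\kappa\cap H$ with $\kappa\in\Theta$. Take its cones of small enough angular diameter that, whenever the closed star of a ray meets $Q$, its slice lies in the interior of $B$. The nonempty slices form a polyhedral complex with the same incidences as the cones they come from. Subdivide $\xi$ accordingly.

For a ray $\rho$ of $\Theta$, let $x_\rho$ be the conewise linear function equal to $1$ on the generator of $\rho$ and to $0$ on the other rays. On a slice $\kappa\cap H$, the $x_\rho$ with $\rho\not\subseteq\kappa$ vanish. Those with $\rho\subseteq\kappa$ are integral affine, and they are linearly independent over $\Z$ by what precedes. Every integral linear form on $\R^{\nu+l}$ is an integer combination of them on $\kappa$. So we can write uniquely
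\[
g_\sigma=\sum_Iw_I(\sigma)\,x_I,\qquad w_I(\sigma)\in\Z,
\]
where $I$ runs over the sets of $m-k$ rays of the cone of $\sigma$, and $x_I=\bigwedge_{\rho\in I}x_\rho$ in a fixed order. Put $w_I(\sigma)=0$ for the other sets $I$, and let
\[
\xi_I=\sum_\sigma w_I(\sigma)\,x_I\otimes\vol_\sigma[\sigma].
\]
On any slice $\tau$, the nonzero $x_I|_\tau$ are linearly independent in $\ext^{m-k}\A(\tau)$. Hence each $\xi_I$ satisfies \eqref{eq:bal} wherever $\xi$ does.

Since $m>k$, the set $I$ is nonempty, and $\xi_I$ is supported in the closed star of any ray of $I$. The $\xi_I$ whose supports meet $Q$ are thus supported in the interior of $B$, and are balanced everywhere. Their sum is a compactly supported section of $\mathcal Z_m(k)$ equal to $\xi$ near $Q$.
\end{proof}

\section{Existence of a support: proof of Theorems~\ref{thm:criterion} and~\ref{thm:GHC}}\label{sec:support}

Fix $0\le c\le\min(p,q)$, and put
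\[
d=p-c,\qquad k=n-p,\qquad j=n-q,\qquad m=n-c=k+d .
\]
Note that $j\le m$.

\subsection{Lowering the level}

\begin{prop}\label{prop:lower}
Suppose that $\alpha\in H^{p,q}(X,\Z)$ lifts to $\HH^q(X,\K^p_d)$. Then its Poincar\'e dual is represented by a cycle $\gamma$ with coefficients in $F_k$ which is the projection of a global section of $L_m\C_j(k)$.
\end{prop}

\begin{proof}
Let $B_\bullet$ be the total complex with terms
\[
B_i=\bigoplus_{s=0}^dP^s\otimes\Gamma\bigl(X,\C_{i-s}(k+s)\bigr),
\]
whose differential combines the boundary and $\delta$. By Lemma~\ref{lem:exact}(1) and Proposition~\ref{prop:soft}, we have $H_j(B)=\HH^q(X,\K^p_d)$. Taking the component $s=0$ and projecting its coefficients to $F_k$ is a morphism of complexes. By Section~\ref{sec:PD}, it sends a lift of $\alpha$ to the Poincar\'e dual of $\alpha$, up to sign.

The level filtration is stable under $K$, so it filters $B$. By softness, taking global sections commutes with passing to graded pieces. Let $m'>m$ and $s\le d$. Then $m'>k+s$, so the sheaf $\mathcal Z_{m'}(k+s)$ is soft. By Lemma~\ref{lem:exact}(2), the complex $\gr_{m'}\C_\bullet(k+s)$ is a soft resolution of it. Hence
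\[
H_i\bigl(\Gamma(X,\gr_{m'}\C_\bullet(k+s))\bigr)=H^{m'-i}\bigl(X,\mathcal Z_{m'}(k+s)\bigr)=0\qquad\text{for }i<m'.
\]
It follows that $\gr_{m'}B$ has no homology in degrees less than $m'$. As $j\le m$, we get $H_j(B/L_mB)=0$. So $H_j(L_mB)\to H_j(B)$ is onto.
\end{proof}

When $p=q=c$, we have $j=k=m$, and $\gamma$ is already a tropical cycle with class $\alpha$.

\subsection{From the level to a cycle}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\gamma$ be as in Proposition~\ref{prop:lower}, and let $x\in X_r$ be a point of its support. Choose a unimodular local fan $\Sigma$ at $x$ such that, near $x$, the chain $\gamma$ is the cylinder over a cellular chain of $\Sigma$. The coefficient of this chain on a cone $\sigma$ is a sum of contractions of multivectors $\vol_\zeta$, with $\zeta\in\Sigma$, $\zeta\supseteq\sigma$ and $\dim\zeta\le m-r$. Let $Z_x$ be the product of the $(m-r)$-skeleton of $\Sigma$ with $\T^r$. Near $x$, then, $\gamma$ is a chain on $Z_x$ with coefficients in the system $F_k$ of $Z_x$.

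We claim that $Z_x$ is contained, near $x$, in the union of the supports of finitely many $m$-dimensional tropical cycles of $X$. Let $\zeta\in\Sigma$ have dimension $m-r$. Choose a maximal cone containing it, and let $\rho_1,\dots,\rho_c$ be the other rays of that cone. Let $f_i$ be the conewise linear function on $\Sigma$ equal to $1$ on the generator of $\rho_i$ and to $0$ on the other rays, pulled back to the chart.

The germ of $f_i$ at $x$ extends to a piecewise integral affine function on $X$. Indeed, we can replace $f_i$ by $\max(-h,\min(f_i,h))$, where
\[
h(v,y)=\max\bigl(0,\min(1-R\|v\|_\infty,\,y_1-R,\dots,y_r-R)\bigr)
\]
for a large integer $R$, and extend by zero. Consider the closure of the intersection product $\dv(f_1)\cdots\dv(f_c)\cdot X_0$ of \cite{AR10}. It has weight $\pm1$ on $\zeta\times\R^r$ near $x$, because intersecting with $\dv(f_i)$ transfers the weight of a cone containing $\rho_i$, up to sign, to its facet opposite to $\rho_i$. This proves the claim.

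By compactness, finitely many points $x$ suffice. A generic integer combination $Z$ of the resulting cycles has the union of their supports as its support. Then $\gamma$ is a chain on $Z$ with coefficients in the system $F_k$ of $Z$. This system injects into that of $X$, so $\gamma$ is a cycle on $Z$. Thus $\alpha$ is supported on $Z$.

If $X$ is projective, we extend each germ $f_i$ instead to a piecewise integral affine function on $\R^\nu$, and write it as a difference of two tropical polynomials. Each intersection product becomes a signed sum of effective cycles. We take for $Z$ the sum of all these effective cycles.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:GHC} and~\ref{thm:range}\,{\rm(1)}]
A class supported in codimension $c$ has Hodge coniveau at least $c$ by Lemma~\ref{lem:easy}. The converse follows from Proposition~\ref{prop:lift} and Theorem~\ref{thm:criterion}.
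\end{proof}

\section{K\"ahler counterexamples: proof of Theorem~\ref{thm:range}\,(2)}\label{sec:example}

This section does not depend on Sections~\ref{sec:lift}--\ref{sec:support}. The graph we use is the one for which Zharkov detected the tropical Ceresa cycle \cite{Zha15}. The determinant in \eqref{eq:A} below is a discrete version of the adjoint form of Collino and Pirola \cite{CP95}, and $\Q$-linear forms on $\R$ enter as they do in Dehn's invariant.

\subsection{The varieties}
Put $\Ci=\R/\Z$. Fix $a\in(0,1/3)$ and $\tau\in\R$ such that $1,a,\tau$ are linearly independent over $\Q$. Choose $\Q$-linear forms $\lambda,\mu\colon\R\to\Q$ with
\[
\lambda(1)=\mu(1)=0,\qquad\lambda(\tau)=1,\qquad\mu(\tau)=0,\qquad\mu(a)=1 .
\]
Both descend to $\Ci$, and we apply them to tuples coordinatewise.

Let $C$ be the complete graph on $v_0,v_1,v_2,v_3$. Give the spokes $v_0v_i$ length $a$ and the rim edges $v_iv_{i+1}$ length $1-3a$, where $i\in\{1,2,3\}$ is taken modulo $3$. Let $u_1=(1,0)$, $u_2=(0,1)$ and $u_3=(-1,-1)$. Define $A=(A_1,A_2)\colon C\to\Ci^2$ by
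\[
A(v_0)=0,\qquad A(v_i)=3a\,u_i,
\]
with slope $3u_i$ from $v_0$ to $v_i$, and slope $u_i-u_{i+1}$ from $v_i$ to $v_{i+1}$. This is consistent, since $(1-3a)(u_i-u_{i+1})\equiv3a(u_{i+1}-u_i)$ modulo $\Z^2$. The outgoing slopes sum to zero at each vertex, because $u_1+u_2+u_3=0$. So $A$ is integral affine.

Choose a point $b_i$ inside the rim edge $v_iv_{i+1}$, and write $A'(b_i)=u_i-u_{i+1}$. The vector $\mu A(b_i)$ is $3u_i$ plus a multiple of $A'(b_i)$, and $\det(u_i,u_{i+1})=1$. Hence
\begin{equation}\label{eq:A}
\sum_iA'(b_i)=0,\qquad\det\bigl(\mu A(b_i),A'(b_i)\bigr)=-3 .
\end{equation}

Cutting $C$ at the $b_i$ leaves a tree $C_0$. For $e\ge0$, consider $C_0\times\Ci\times\Ci^{e+1}$, with coordinates $(b,y,z_0,\dots,z_e)$. Glue it back over each $b_i$ by the translation $y\mapsto y+\tau$, in the direction from $v_i$ to $v_{i+1}$. We obtain a compact smooth tropical variety $\X_e=\X_0\times\Ci^e$ of dimension $e+3$. Moving $b_i$ along its edge gives an isomorphic variety.

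These varieties are K\"ahler. On the open star of a vertex of $C$, take the square of the distance to the vertex. It is the restriction of $x_1^2-x_1x_2+x_2^2$ to the tropical line with rays $u_1,u_2,u_3$. Two such functions differ by an affine function on a common edge. Adding $y^2+\sum z_i^2$ in local coordinates gives the required potentials.

\subsection{The class}
For an integral affine map $f\colon C\to\Ci$, consider the section $b\mapsto(b,0,f(b))$ of $\X_0$ over $C_0$. Frame each edge by its tangent vector $\partial_b+f'\partial_{z_0}$. This chain has boundary only over the $b_i$. Close it up there by segments of length $|\tau|$ in the $y$-direction, with coefficient $\partial_b+f'(b_i)\partial_{z_0}$. We get a cycle $\gamma_f$ with coefficients in $F_1$. Put
\[
\gamma=[\gamma_{A_2}]-[\gamma_{0}]\in H_{1,1}(\X_0,\Z).
\]
Only the added segments contribute to the eigenwave. The terms in $\partial_y\wedge\partial_b$ cancel in the difference, since the fibres over $C$ are connected. So the eigenwave of $\gamma$ is the class of a point with coefficient
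\[
\pm\tau\sum_iA_2'(b_i)\,\partial_y\wedge\partial_{z_0},
\]
which is zero by \eqref{eq:A}. The Poincar\'e dual $\alpha\in H^{2,2}(\X_0,\Z)$ of $\gamma$ thus satisfies $N\alpha=0$.

Let $\gamma^{(e)}\in H_{e+1,1}(\X_e,\Z)$ be the product of $\gamma$ with a point of $\Ci^e$ carrying the coefficient $\partial_{z_1}\wedge\dots\wedge\partial_{z_e}$.

\begin{prop}\label{prop:example}
Let $Z\subset\X_e$ be a closed polyhedral subspace of dimension at most $e+1$. Then $\gamma^{(e)}$ is not in the image of $H_{e+1,1}(Z,\Q)$.
\end{prop}

\begin{proof}
Suppose that a cycle $\Gamma$ on $Z$, with rational coefficients, represents $\gamma^{(e)}$. Write it as a finite sum of oriented segments, each lying over an edge of $C$ and carrying a multivector $w$ of degree $e+1$. Call a point of $C$ \emph{generic} if it is neither a vertex nor the image of an endpoint of a segment. We may assume that the $b_i$ are generic.

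\smallskip
\emph{Step 1: conserved quantities.} The coefficient $w$ of a segment is a combination of unit multivectors of $(e+1)$-dimensional polyhedra of $Z$ containing the segment. If $v$ is a vector along the segment, then $\lambda(v)$ and $\mu(v)$ are tangent to each of these polyhedra, whose tangent spaces are rational. So $\lambda(v)\wedge w=\mu(v)\wedge w=0$. Consequently, for any integral affine map $\Phi$ to a power of $\Ci$, the multivectors
\[
\mu\Phi(x)\wedge d\Phi(w)\qquad\text{and}\qquad\lambda\Phi(x)\wedge\mu\Phi(x)\wedge d\Phi(w)
\]
are constant along the segment.

Let $\Theta(x,w)$ be a function which is linear in $w$ and constant along the segments of $\Gamma$. Its \emph{flux} at a generic point $b$, in a given direction, is the sum of the values $\pm\Theta(x,w)$ at the points where $\Gamma$ crosses the fibre of $b$. The sign is that of the crossing. Since $\Gamma$ is a cycle, if $\Theta$ is defined over a tree with generic endpoints, its outward fluxes at these endpoints sum to zero.

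\smallskip
\emph{Step 2: the first conservation law.} Let $f$ be an integral affine map from a subtree $U$ to $\Ci$. Put $z=(z_0,\dots,z_e)$ and $\Phi_f=(f,z)$, and define
\[
\Xi_f(x,w)=\det\bigl(\mu\Phi_f(x)\wedge d\Phi_f(w)\bigr),
\]
where $\det$ is the coefficient of a multivector of top degree. Over an edge, write $w=\partial_b\wedge w_1+w_2$ with $w_1$ and $w_2$ vertical. Then
\[
\Xi_f=\mu(f)\det\bigl(dz(w)\bigr)-f'\det\bigl(\mu(z)\wedge dz(w_1)\bigr).
\]
The flux of $\Xi_f$ at $b$ therefore has the form
\begin{equation}\label{eq:flux}
\mu(f(b))\,s(b)-f'(b)\,\kappa(b),
\end{equation}
where $s$ and $\kappa$ do not depend on $f$, and $\kappa$ does not depend on the direction.

The number $s(b)$ is the value on $\Gamma$ of the cocycle that evaluates $dz_0\wedge\dots\wedge dz_e$ at the crossings with the fibre of $b$. It depends only on the class of $\Gamma$. Computing it on $\gamma^{(e)}$ gives $s(b)=A_2'(b)$.

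The expression $\mu(f)A_2'-f'\mu(A_2)$ is constant along the edges of $U$, and its outgoing values sum to zero at each vertex. So its outward values at the endpoints of $U$ sum to zero. Subtracting this from the conservation law for $\Xi_f$, we get
\[
\sum_{b\in\partial U}f'(b)\bigl(\kappa(b)-\mu A_2(b)\bigr)=0 .
\]
Take for $U$ an interval or a tripod, and for the outward slopes of $f$ any integers with sum zero. It follows that $\kappa-\mu A_2$ takes a single value $\kappa_0$ on all generic points.

\smallskip
\emph{Step 3: the second conservation law.} Over the tree $C_0$, put $\Phi=(y,A_1,z)$ and
\[
\Psi(x,w)=\det\bigl(\lambda\Phi(x)\wedge\mu\Phi(x)\wedge d\Phi(w)\bigr).
\]
Replacing $y$ by $y+\tau$ leaves $\mu\Phi$ unchanged and adds the first basis vector to $\lambda\Phi$. So it adds $\Xi_{A_1}$ to $\Psi$. The outward fluxes of $\Psi$ at the six ends of $C_0$ sum to zero. Hence the fluxes of $\Xi_{A_1}$ at $b_1,b_2,b_3$, in the direction of the rim, sum to zero. By \eqref{eq:flux}, Step 2 and \eqref{eq:A}, this sum is
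\[
\sum_i\det\bigl(\mu A(b_i),A'(b_i)\bigr)-\kappa_0\sum_iA_1'(b_i)=-9,
\]
a contradiction.
\end{proof}

For $e=0$, this says that no nonzero multiple of the Hodge class $\alpha$ is the class of a tropical curve on the K\"ahler threefold $\X_0$.

\subsection{The remaining bidegrees}

\begin{proof}[Proof of Theorem~\ref{thm:range}\,{\rm(2)}]
We have $2\le c\le\min(p,q)$ and $p+q-c\le n-1$. The cohomology of $\Ci$ has the basis $1$, $dz$, $\vartheta$, $dz\cup\vartheta$, of bidegrees $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$. We have $N(dz)=\pm\vartheta$, and $N$ kills the other three classes.

On $\X_{n-3}=\X_0\times\Ci^{n-3}$, let $\beta$ be the product of $\alpha$ with
\begin{itemize}
\item $c-2$ factors $dz\cup\vartheta$,
\item $p-c$ factors $dz$,
\item $q-c$ factors $\vartheta$, and
\item $n-1-(p+q-c)$ factors $1$.
\end{itemize}
It has bidegree $(p,q)$. Since $N\alpha=0$, the classes $N^s\beta$ are rational, and they vanish for $s>p-c$. Their span shows that $\beta$ has Hodge coniveau at least $c$.

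Suppose that $\beta$ is supported, with rational coefficients, on a closed polyhedral subspace $Z$ of dimension at most $n-c$. The rational classes supported on $Z$ are stable under cup product with any class. They are also stable under the $N_a$, as in Lemma~\ref{lem:easy}. So we may apply $N^{p-c}$ to $\beta$, and then multiply by $\vartheta$ in each factor equal to $1$. We find that the product of $\alpha$ with $c-2$ point classes and $e=n-1-c$ factors $\vartheta$ is supported on $Z$.

Push its Poincar\'e dual forward under the projection $\X_{n-3}\to\X_e$ that forgets the $c-2$ circles carrying the point classes. We obtain $\pm\gamma^{(e)}$, and it comes from the image of $Z$, which has dimension at most $n-c=e+1$. This contradicts Proposition~\ref{prop:example}.
\end{proof}

\end{document}
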